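\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{hypothesis}[theorem]{Hypothesis}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Obs}{\mathcal{O}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\jp}[1]{\langle #1\rangle}
\newcommand{\cov}[3]{\langle #1;#2\rangle_{#3}}
\newcommand{\negl}{O(r^{-\infty})}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}

\title{A lower bound on correlations for interacting quantum Hall states}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that a gapped, charge conserving ground state of lattice spins or fermions in two dimensions, with non-zero Hall conductance, has correlations of size at least $\exp(-r^{96})$ at every large distance $r$. Thus neither the integer nor the fractional Hall effect can occur if the correlations have finite range, or decay like $\exp(-r^s)$ with $s>96$. This is a weak form of a conjecture of Kapustin and Fidkowski. We assume no translation invariance and no special structure of the Hamiltonian.
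\end{abstract}

\section{Introduction}

A spectral gap makes the correlations of a ground state decay at least exponentially \cite{HK,NS}. A non-zero Hall conductance is expected to prevent them from decaying too fast. For periodic free fermions this follows from algebraic geometry \cite{CMST,DR,BK}: the Fermi projection of a Chern insulator never has finite range, and it cannot decay superexponentially if the Hamiltonian has finite range. For interacting systems, Kapustin and Fidkowski \cite{KF} proved that local commuting projector Hamiltonians have zero Hall conductance. They conjectured that the integer and fractional Hall effects are both absent whenever all local correlations decay faster than every exponential.

Later results are of two kinds. Some keep a special form of the Hamiltonian, such as commuting \cite{ZLB} or quadratic and frustration-free \cite{BDF}. Others replace the decay of correlations by a quantum Markov property, either exact \cite{LLMS} or approximate \cite{Y}. The Markov property does not follow from the decay of correlations, and can fail in states whose correlations have finite range \cite{KB}. To our knowledge, no lower bound on the ordinary correlations of a general interacting Hall state has appeared, even one saying that their range is infinite.

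In this paper we prove such a bound. It applies whatever the topological order of the state, and so covers fractional Hall states and $U(1)$-invariant chiral spin liquids. We first describe the framework, which is that of \cite{KS}.

On $\Z^2$ we use the norm $|x|=\max(|x_1|,|x_2|)$, and we write $\jp{x}=1+|x|$ and $B(p,t)=\{x:|x-p|\le t\}$. A \emph{rectangle} is a product of two finite intervals of integers. Each site carries a finite dimensional space of spins or fermions, and a charge $q_x$. This is an even self-adjoint operator at $x$ with integer spectrum, and $\|q_x\|\le q$ for all $x$. For a finitely supported function $f$ and a finite set $X$ we put
$$
Q(f):=\sum_x f(x)q_x,\qquad Q_X:=Q(1_X).
$$
By an \emph{observable} we mean an even element of the quasi-local algebra that is invariant under the group $U(1)$ generated by the charges. We denote by $\Obs_X$ the observables supported in $X$. Observables with disjoint supports commute, and $\Obs_X$ commutes with $Q_Y$ if $X\subset Y$. The normalized partial trace $\E_{p,t}$ maps observables into $\Obs_{B(p,t)}$.

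\begin{hypothesis}\label{H-main}
Throughout the paper $H=\sum_pH_p$, where the $H_p$ are uniformly bounded self-adjoint observables with $\|H_p-\E_{p,t}H_p\|\le Ce^{-t/C}$. The state $\omega$ is an even ground state of $H$, and $0$ is a simple isolated eigenvalue of $H$ in the GNS representation of $\omega$. We denote the cyclic vector by $\psi$.
\end{hypothesis}

Let $\mathcal I$ be the quasi-adiabatic inverse of the Liouvillian of $H$ (see \cite{HW} and \cite[\S2.2]{KS}), and let $k_{p,x}:=\mathcal I(i[H_p,q_x])$. These are self-adjoint observables. We recall from \cite[\S\S2.1--2.3]{KS} the following properties, valid for every $N$. The estimates come from the Lieb--Robinson bound and exponential clustering.
\begin{itemize}
\item[(K1)] $\omega(k_{p,x})=0$, \ $\sum_xk_{p,x}=0$ \ and \ $\sum_pk_{p,x}\psi=(q_x-\omega(q_x))\psi$.
\item[(K2)] $\|k_{p,x}\|\le C_N\jp{x-p}^{-N}$ \ and \ $\|k_{p,x}-\E_{p,t}k_{p,x}\|\le C_Nt^{-N}\jp{x-p}^{-N}$.
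\item[(K3)] $|\omega(k_{p,x}k_{p',y})|\le C_N\jp{x-p}^{-N}\jp{y-p'}^{-N}\jp{p-p'}^{-N}$.
\end{itemize}
The Hamiltonian enters our proofs only through (K1)--(K3). For a function $G$ of polynomial growth we put
$$
K_p(G):=\sum_xG(x)k_{p,x}=\sum_x\big(G(x)-G(p)\big)k_{p,x}.
$$

\begin{definition}\label{D-sigma}
Let $\theta_j$ be the indicator function of $\{x_j>0\}$. The \emph{Hall conductance} of $\omega$ is
$$
\sigma:=i\sum_{p,p'}\omega\big([K_p(\theta_1),K_{p'}(\theta_2)]\big).
$$
\end{definition}

The sum converges absolutely (Lemma \ref{L-sigma}). This is the Kubo formula in the form given in \cite[\S4]{KS}, in units $e=\hbar=1$.

\begin{definition}\label{D-kappa}
For an integer $r\ge1$ and a set $X$ we write $X^+:=\{x:\dist(x,X)\le r\}$. Let $R:=\exp(r^{96})$. We denote by $\kappa(r)$ the maximum of
$$
|\omega(ab)-\omega(a)\omega(b)|
$$
over all rectangles $X\subset B(0,r^{32})$ and all $a\in\Obs_X$ and $b\in\Obs_{B(0,R)\setminus X^+}$ of norm at most $1$.
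\end{definition}

Our main result is a lower bound for this quantity at each scale.

\begin{theorem}\label{Main-1}
Assume Hypothesis \ref{H-main}. There is a constant $C$, depending only on $q$ and on the constants in (K2) and (K3), such that for every $r\ge1$
$$
\kappa(r)\le\exp(-r^{96})\quad\Longrightarrow\quad|\sigma|\le C/r .
$$
In particular, if $\sigma\ne0$ then $\kappa(r)>\exp(-r^{96})$ for all $r>C/|\sigma|$.
\end{theorem}

Since the constant is uniform, any site may be taken as the origin. The Theorem implies that the Hall conductance vanishes when the correlations decay fast enough.

\begin{theorem}\label{Main-2}
Assume Hypothesis \ref{H-main}. Suppose that there are $s>96$ and $A,c,n>0$ such that, for all disjoint finite sets $X,Y$ and all $a\in\Obs_X$, $b\in\Obs_Y$,
\begin{equation}\label{cluster}
|\omega(ab)-\omega(a)\omega(b)|\le A\,(|X|\,|Y|)^n\,\|a\|\,\|b\|\,e^{-c\,\dist(X,Y)^s}.
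\end{equation}
Then $\sigma=0$. In particular $\sigma=0$ if there is $r_0$ such that $\omega(ab)=\omega(a)\omega(b)$ whenever $\dist(X,Y)>r_0$.
\end{theorem}

\begin{remark}
Theorem \ref{Main-2} falls short of the conjecture in \cite{KF}. We need decay faster than $\exp(-r^{96})$, with control in the size of the supports, and not merely faster than every exponential. The conjecture as stated remains open. On the other hand, \cite{KF} deals with Hamiltonians of finite range, and we do not need this restriction. We have not tried to optimize the exponent $96$. The Gaussian decay in the lowest Landau level suggests that, in our generality, it cannot be lowered below $2$.
\end{remark}

The same bound has an entropic form. Let $S(X)$ be the von Neumann entropy of the restriction of $\omega$ to $X$. The entanglement bootstrap \cite{SKK} rests on two axioms, called A0 and A1. The results of \cite{LLMS,Y} show that Hall states violate A1, the Markov property. Axiom A0 is the vanishing of the left hand side of (\ref{A0}) below, and we show that it fails as well.

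\begin{theorem}\label{Main-3}
Assume Hypothesis \ref{H-main} for a spin system, and suppose that $\sigma\ne0$. Then for every large $r$ there is a rectangle $X\subset B(0,r^{32})$ such that
\begin{equation}\label{A0}
S(X)+S(X^+)-S(X^+\setminus X)\ \ge\ \tfrac12\exp(-2r^{96}).
\end{equation}
\end{theorem}

All three theorems rest on the following observation.

\emph{Weight the state by $e^{Q(f)}$, where $f$ is large and varies slowly on each side of a thin ring. If the correlations are too small to be amplified by the weight, the Hall conductance survives away from the ring. It then makes the free energy of the ring strictly subharmonic in a complex parameter, by more than a ring of bounded charge can sustain.}

Exponential weights are the classical tool for upper bounds on decay \cite{CT}; here they give a lower bound. The inequality between charge fluctuations and $\sigma$ in Lemma \ref{L-laplace} is a local version, for weighted states, of the bound on the structure factor in \cite{OF}. Lemma \ref{L-mix} is a linked cluster argument stopped at a finite order. As in \cite{LLMS}, what is finally contradicted is the boundedness of the charge in a finite region.

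In Section 2 we prove an abstract inequality for convex and subharmonic functions. Section 3 verifies its hypothesis and proves Theorem \ref{Main-1}. Sections 4 and 5 derive the other two theorems.

\section{An abstract convexity estimate}

\begin{hypothesis}\label{H-abs}
Let $\lambda,M,E>0$, $\alpha\in\mathbb R$, and let $n\ge1$ be an integer. Let $\Lambda_1,\dots,\Lambda_J$ be convex functions on $\mathbb R$ whose sum $\Lambda$ is $M$-Lipschitz, and let $\gamma_1,\dots,\gamma_J$ be complex numbers with $|\gamma_j|\le2$. We suppose that for each $\mu\in[0,2n\lambda]$ there is a real $C^2$ function $\Phi_\mu$ on the disc $\{z\in\mathbb C:|z|\le\lambda\}$ such that, on this disc:
\begin{enumerate}
\item $\Delta\Phi_\mu\ge\alpha$;
\item $\big|\Phi_\mu(z)-\sum_j\Lambda_j\big(\mu+\re(\gamma_jz)\big)\big|\le E$.
\end{enumerate}
\end{hypothesis}

\begin{proposition}\label{P-abs}
Under Hypothesis \ref{H-abs} we have $\displaystyle\alpha\le\frac{8M}{n\lambda}+\frac{8E}{\lambda^2}$.
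\end{proposition}

\begin{proof}
Put $d(\mu):=\Lambda(\mu+2\lambda)-2\Lambda(\mu)+\Lambda(\mu-2\lambda)$. The sum $\sum_{k=1}^nd(2k\lambda)$ telescopes and is at most $4\lambda M$. So we can fix $\mu\in[0,2n\lambda]$ with $d(\mu)\le4\lambda M/n$. For $|t|\le2\lambda$, convexity gives
$$
\Lambda_j(\mu+t)\le\frac{2\lambda+t}{4\lambda}\Lambda_j(\mu+2\lambda)+\frac{2\lambda-t}{4\lambda}\Lambda_j(\mu-2\lambda).
$$
We take $t=\re(\gamma_jz)$, which has mean zero on the circle $|z|=\lambda$, and sum over $j$. Since $\Phi_\mu-\alpha|z|^2/4$ is subharmonic, we obtain
$$
\frac{\alpha\lambda^2}{4}\le\frac1{2\pi}\int_0^{2\pi}\Phi_\mu(\lambda e^{i\vartheta})\,d\vartheta-\Phi_\mu(0)\le\frac{d(\mu)}2+2E\le\frac{2\lambda M}{n}+2E.\qedhere
$$
\end{proof}

\section{Proof of Theorem \ref{Main-1}}

In this section all constants depend only on $q$ and on the constants in (K2) and (K3). We first express $\sigma$ through the coordinate functions $x_1,x_2$.

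\begin{lemma}\label{L-sigma}
The sum defining $\sigma$ converges absolutely, and $|\sigma|\le C$. If $L\ge1$ is an integer and $D=B(0,L)$, then
$$
i\sum_{p,p'\in D}\omega\big([K_p(x_1),K_{p'}(x_2)]\big)=4\sigma L^2+O(L).
$$
\end{lemma}

\begin{proof}
For $m\in\Z^2$ let $\theta_{j,m}$ be the indicator function of $\{x_j>m_j\}$, and put
$$
s_m(p,p'):=i\,\omega\big([K_p(\theta_{1,m}),K_{p'}(\theta_{2,m})]\big).
$$
If $\theta_{j,m}(x)\ne\theta_{j,m}(p)$ then $|x-p|\ge|p_j-m_j|$. Hence (K3) gives
\begin{equation}\label{sm}
|s_m(p,p')|\le C_N\jp{p_1-m_1}^{-N}\jp{p'_2-m_2}^{-N}\jp{p-p'}^{-N}\le C_N'\big(1+|p-m|+|p'-m|\big)^{-N}.
\end{equation}
Thus $\sigma_m:=\sum_{p,p'}s_m(p,p')$ converges absolutely and is bounded, and $\sigma_0=\sigma$.

The difference $\sigma_m-\sigma_{m+(1,0)}$ is the absolutely convergent sum, over the sites $x$ with $x_1=m_1+1$, of
$$
i\sum_{p,p'}\omega\big([k_{p,x},K_{p'}(\theta_{2,m})]\big)=i\sum_y\theta_{2,m}(y)\sum_{p,p'}\omega\big([k_{p,x},k_{p',y}]\big).
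$$
For fixed $x$ the rearrangement is justified by (K3). By (K1) the inner sum equals $\omega([q_x,q_y])=0$. The other direction is the same, so $\sigma_m=\sigma$ for all $m$.

Since $x_j-p_j=\sum_{m_j\in\Z}\big(\theta_{j,m}(x)-\theta_{j,m}(p)\big)$, the sum in the statement equals $\sum_{m\in\Z^2}\sum_{p,p'\in D}s_m(p,p')$. It differs from $\sum_{m\in D}\sigma_m=(2L+1)^2\sigma$ only by terms in which the boundary of $D$ separates $m$ from $p$ or from $p'$. By (\ref{sm}) these terms add up to $O(L)$.
\end{proof}

As $|\sigma|\le C$, it is enough to prove the Theorem for large $r$. For the rest of the section we fix a large $r$ and suppose that
\begin{equation}\label{assume}
\kappa(r)\le\delta:=\exp(-r^{96}).
\end{equation}
We write $\negl$ for a quantity bounded by $C_Nr^{-N}$ for every $N$, and we set
$$
\ell:=r^{31},\qquad\lambda:=r^{23},\qquad\rho:=27r,\qquad\Gamma:=B(0,4\ell).
$$

For a real, finitely supported $f$ we define the free energy, the weighted state and its covariance by
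$$
F(f):=\log\omega\big(e^{Q(f)}\big),\qquad
\omega_f(a):=\frac{\omega\big(e^{Q(f)/2}ae^{Q(f)/2}\big)}{\omega\big(e^{Q(f)}\big)},\qquad
\cov abf:=\omega_f(a^*b)-\overline{\omega_f(a)}\,\omega_f(b).
$$
Since the charges commute, $F$ is convex and
\begin{equation}\label{Lip}
|F(f)-F(f')|\le q\,\|f-f'\|_1 ,
\end{equation}
where $\|\cdot\|_1$ is the $\ell^1$ norm. We call $f$ \emph{admissible} if it is real, supported in $\Gamma$, and $|f|\le3r^{33}$. In that case $\|Q(f)\|\le Cr^{95}$. The weight can therefore amplify an error of size $\delta$ to at most $\delta\exp(Cr^{95})=\negl$.

The next lemma says that a weight which is constant near a rectangle is not felt inside it, however large the constant.

\begin{lemma}\label{L-dec}
Let $f$ be admissible and let $X\subset\Gamma$ be a rectangle.
\begin{enumerate}
\item If $f$ is constant on $X^+$, $a\in\Obs_X$ and $b\in\Obs_{\Gamma^+\setminus X^+}$, then
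$$\omega_f(ab)=\omega(a)\,\omega_f(b)+\negl\|a\|\,\|b\|.$$
\item If $f$ is constant on $X^+$, and $f'$ is admissible and supported in $X$, then
$$F(f+f')=F(f)+F(f')+\negl.$$
\item For every $a\in\Obs_\Gamma$ we have $\cov a{Q_{\Gamma^+}}f=\negl\|a\|$.
\end{enumerate}
\end{lemma}

\begin{proof}
We first show that the charge in $X^+$ can be measured from outside. Let $W:=B(0,R/2)$, where $R=1/\delta$. By (K1),
$$
(Q_W-\omega(Q_W))\psi=\sum_pK_p(1_W)\psi ,
$$
and by (K2), $\|K_p(1_W)\|\le C_N\jp{|p|-R/2}^{-N}$. We discard the terms with $\big||p|-R/2\big|>R/8$ and apply $\E_{p,R/8}$ to the others. This changes the sum by at most $C/R$ in norm, and gives a self-adjoint observable $K'$ supported in $\{R/4\le|x|\le3R/4\}$. Hence
$$
Z:=K'+\omega(Q_W)-Q_{W\setminus X^+}\in\Obs_{B(0,R)\setminus X^+}\qquad\text{satisfies}\qquad\|(Q_{X^+}-Z)\psi\|\le C\delta .
$$

Let $\varphi$ be a real function on the spectrum of $Q_{X^+}$. This spectrum consists of integers, so $\varphi$ extends to $\mathbb R$ with the same supremum $\|\varphi\|_\infty$ and with Lipschitz constant at most $2\|\varphi\|_\infty$. Since $Z$ commutes with $Q_{X^+}$, the joint spectral theorem gives
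$$
\|(\varphi(Q_{X^+})-\varphi(Z))\psi\|\le C\delta\|\varphi\|_\infty .
$$
We apply (\ref{assume}) to $a$ and $b\varphi(Z)$. For $a\in\Obs_X$ and $b\in\Obs_{\Gamma^+\setminus X^+}$ we obtain
\begin{equation}\label{basic}
\big|\omega\big(ab\,\varphi(Q_{X^+})\big)-\omega(a)\,\omega\big(b\,\varphi(Q_{X^+})\big)\big|\le C\delta\,\|a\|\,\|b\|\,\|\varphi\|_\infty .
\end{equation}

Suppose that $f=c$ on $X^+$, and write $f=c1_{X^+}+f''$. Both $a$ and $b$ commute with $Q_{X^+}$, and $a$ commutes with $Q(f'')$. Thus
$$
e^{Q(f)/2}ab\,e^{Q(f)/2}=a\,\big(e^{Q(f'')/2}be^{Q(f'')/2}\big)\,e^{cQ_{X^+}}.
$$
Since $\omega(e^{Q(f)})\ge\exp(-Cr^{95})$, inequality (\ref{basic}) gives point 1 with the error $\delta\exp(Cr^{95})\|a\|\|b\|$. Taking $a=e^{Q(f')}$ and $b=1$ in this more precise form gives point 2, because $F(f+f')-F(f)=\log\omega_f(e^{Q(f')})$.

For point 3 we use (\ref{basic}) with $X=\Gamma$, $b=1$, $\varphi(t)=t$, and with $e^{Q(f)/2}a^*e^{Q(f)/2}$ in place of $a$. This gives
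$$
\omega_f(a^*Q_{\Gamma^+})=\omega_f(a^*)\,\omega(Q_{\Gamma^+})+\negl\|a\|.
$$
The case $a=1$ reads $\omega_f(Q_{\Gamma^+})=\omega(Q_{\Gamma^+})+\negl$, and the claim follows.
\end{proof}

We say that $f$ is \emph{slowly varying at $p$} if $B(p,2\rho)\subset\Gamma$ and $|f(x)-f(p)|\le400\,r^{-7}$ for $x\in B(p,2\rho)$. Near such a point $\omega_f$ is close to $\omega$, and it has almost no long range correlations.

\begin{lemma}\label{L-mix}
Let $f$ be admissible and slowly varying at $p$.
\begin{enumerate}
\item If $a,b\in\Obs_{B(p,2\rho-r)}$, then $|\cov abf-\cov ab0|\le Cr^{-5}\|a\|\,\|b\|$.
\item If $a\in\Obs_{B(p,r)}$ and $b\in\Obs_{\Gamma^+\setminus B(p,\rho)}$, then $|\cov abf|\le Cr^{-130}\|a\|\,\|b\|$.
\end{enumerate}
\end{lemma}

\begin{proof}
{\sf Point 1.} Put $u:=(f-f(p))1_{B(p,2\rho)}$ and $\tilde f:=f-u$. Then $\|u\|_1\le Cr^{-5}$, and $\tilde f$ is admissible and constant on $B(p,2\rho)$. For $c\in\Obs_{B(p,2\rho-r)}$, Lemma \ref{L-dec}(1) gives
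$$
\omega_f(c)=\frac{\omega_{\tilde f}\big(e^{Q(u)/2}ce^{Q(u)/2}\big)}{\omega_{\tilde f}\big(e^{Q(u)}\big)}=\omega_{\tilde f}(c)+O(r^{-5})\|c\|=\omega(c)+O(r^{-5})\|c\|.
$$
We apply this to $a$, $b$ and $a^*b$.

{\sf Point 2.} The covariance is linear in $b$ and does not change if a constant is added to $b$. So we may suppose that $\|a\|\le1$ and $1\le b\le2$. This time let $B:=B(p,\rho)$, $u:=(f-f(p))1_B$ and $\tilde f:=f-u$. Since $b$ is positive and commutes with $\Obs_B$, the formula
$$
\tau_b(c):=\omega_{\tilde f}(cb)/\omega_{\tilde f}(b)
$$
defines a state on $\Obs_B$. For $v:B\to\mathbb C$ with $q\|v\|_1<1/2$ we put
$$
\Psi_b(v):=\frac{\tau_b\big(e^{Q(v)/2}ae^{Q(v)/2}\big)}{\tau_b\big(e^{Q(v)}\big)},\qquad\Xi:=\Psi_b-\Psi_1 .
$$
The denominator has modulus at least $2-e^{1/2}>1/3$. Hence $\Xi$ is holomorphic and $|\Xi|\le10$. Moreover $\Psi_b(u)=\omega_f(ab)/\omega_f(b)$, so that
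\begin{equation}\label{Xi}
|\omega_f(ab)-\omega_f(a)\omega_f(b)|\le2\,|\Xi(u)| .
\end{equation}

Suppose that $v$ is supported on at most $25$ sites. Then it vanishes on one of the $26$ shells $\{jr<|x-p|\le(j+1)r\}$, $1\le j\le26$. For this $j$ let $X:=B(p,jr)$, so that $X^+\subset B$. Write $v=v'+v''$, with $v'$ supported in $X$ and $v''$ supported outside $X^+$, and let $a':=e^{Q(v')/2}ae^{Q(v')/2}\in\Obs_X$. Lemma \ref{L-dec}(1), applied to $\tilde f$, gives
\begin{align*}
\tau_b\big(a'e^{Q(v'')}\big)&=\omega(a')\,\tau_b\big(e^{Q(v'')}\big)+\negl,\\
\tau_b\big(e^{Q(v')}e^{Q(v'')}\big)&=\omega\big(e^{Q(v')}\big)\,\tau_b\big(e^{Q(v'')}\big)+\negl .
\end{align*}
Thus $\Psi_b(v)=\omega(a')/\omega(e^{Q(v')})+\negl$. The main term does not depend on $b$, so $\Xi(v)=\negl$ for all such $v$.

A monomial of degree at most $25$ in the variables $v(x)$ involves at most $25$ sites. By Cauchy's inequalities on the polydisc $|v(x)|\le1/(100q)$ in those variables, its coefficient in the Taylor series of $\Xi$ is $\negl$. The number of these monomials is polynomial in $r$. Hence the Taylor polynomial of degree $25$ of $t\mapsto\Xi(tu)$ is $\negl$ at $t=1$. This function is holomorphic and bounded by $10$ for $|t|\le r^5/C$, so the remainder at $t=1$ is $O(r^{-5\cdot26})$. By (\ref{Xi}), with $a^*$ in place of $a$, the proof is complete.
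\end{proof}

We now choose the weights. Let
$$
g(x):=\min\big\{1,\,(3-|x|/\ell)_+\big\}\,\frac{x_1+ix_2}{\ell}.
$$
This function equals $(x_1+ix_2)/\ell$ on $B(0,2\ell)$ and vanishes outside $B(0,3\ell)$. It is bounded by $5$, and its Lipschitz constant is at most $6/\ell$. We divide the lattice into a square, a thin ring and the exterior:
$$
\Omega_1:=B(0,\ell),\qquad\Sigma:=\Omega_1^+\setminus\Omega_1,\qquad\Omega_2:=\Z^2\setminus\Omega_1^+ .
$$
For $0\le\mu\le2r^{33}$ and $|z|\le\lambda$ we put
$$
h:=\re(zg),\qquad f_1:=(\mu+h)1_{\Omega_1},\qquad f_2:=(\mu+h)1_{\Omega_2}-\mu ,
$$
\begin{equation}\label{Phi}
\Phi_\mu(z):=F(f_1)+F(f_2)-F(h).
\end{equation}
The functions $h$, $f_1$ and $f_2$ are admissible. The Lipschitz constant of $h$ is at most $6r^{-8}$, so $h$ is slowly varying at every point of $B(0,3\ell+r)$.

The following lemma is the only place where the Hall conductance enters.

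\begin{lemma}\label{L-laplace}
For $0\le\mu\le2r^{33}$ and $|z|\le\lambda$ we have $\Delta\Phi_\mu(z)\ge8|\sigma|-C/r$.
\end{lemma}

\begin{proof}
For a complex function $G$ of finite support let $V_f(G):=\cov{Q(G)}{Q(G)}f$. Since the charges commute, this is the sum of the variances of $Q(\re G)$ and $Q(\operatorname{Im}G)$ in $\omega_f$. In particular
\begin{equation}\label{conj}
V_f(G)=V_f(\overline G).
\end{equation}
Differentiating (\ref{Phi}) twice, we get
\begin{equation}\label{DeltaPhi}
\Delta\Phi_\mu=V_{f_1}(g1_{\Omega_1})+V_{f_2}(g1_{\Omega_2})-V_h(g).
\end{equation}

{\sf Step 1: the last term.} The matrix $c_f(x,y):=\cov{q_x}{q_y}f$ is real and symmetric. Hence
$$
V_f(g)=\sum_{x\in\Gamma}|g(x)|^2\cov{q_x}{Q_{\Gamma^+}}f-\frac12\sum_{x,y\in\Gamma^+}|g(x)-g(y)|^2c_f(x,y).
$$
We compare $f=h$ with $f=0$. The first sum is $\negl$ by Lemma \ref{L-dec}(3). In each non-zero term of the second sum one of the two points lies in $B(0,3\ell)$, so Lemma \ref{L-mix} applies at that point. There are $O(\ell^2r^2)$ pairs with $|x-y|\le\rho$, and each of their terms changes by $O\big((r/\ell)^2r^{-5}\big)$. The other pairs contribute $O(\ell^4r^{-130})=O(r^{-6})$. Therefore
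\begin{equation}\label{step1}
V_h(g)=V_0(g)+O(r^{-1}).
\end{equation}

{\sf Step 2: the unweighted state.} Let $G$ be either $g$ or $\overline g$. By (K2) and (K3),
$$
\|K_p(G)\|\le C\ell^{-1},\qquad\big|\omega\big(K_p(G)^*K_{p'}(G)\big)\big|\le C_N\ell^{-2}\jp{p-p'}^{-N}.
$$
Consider the sets
$$
D_1:=B(0,\ell-2\rho),\qquad D_2:=\{\ell+r+2\rho<|p|\le3\ell+r\},\qquad D_0:=B(0,3\ell+r)\setminus(D_1\cup D_2),
$$
and put $\xi_j:=\sum_{p\in D_j}K_p(G)\psi$ and $\nu_j(G):=\|\xi_j\|^2\le C$. For $|p|>3\ell+r$ we have $\|K_p(G)\|\le C_N(|p|-3\ell)^{-N}$. So (K1) gives
$$
\big(Q(G)-\omega(Q(G))\big)\psi=\xi_0+\xi_1+\xi_2+\negl .
$$
The set $D_0$ has $O(r\ell)$ points, so $\langle\xi_0,\xi_j\rangle=O(r/\ell)$ for $j=0,1,2$. Also $\langle\xi_1,\xi_2\rangle=\negl$, because $\dist(D_1,D_2)>r$. Consequently
\begin{equation}\label{step2a}
V_0(g)=\nu_1(G)+\nu_2(G)+O(r/\ell).
\end{equation}
Now fix $j\in\{1,2\}$ and put $T_p:=\E_{p,r}K_p(G)$ and $T:=\sum_{p\in D_j}T_p$. Then $\|T_p\|\le C/\ell$. By (K2), $T$ differs from $\sum_{p\in D_j}K_p(G)$ by $\negl$ in norm. Hence
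\begin{equation}\label{step2b}
\cov TT0=\nu_j(G)+\negl,\qquad\cov T{Q(G)}0=\nu_j(G)+O(r/\ell).
\end{equation}

{\sf Step 3: the first two terms.} We transfer (\ref{step2b}) to the state $\omega_{f_j}$. For $p\in D_j$ we have $B(p,2\rho)\subset\Omega_j$, so $f_j$ is slowly varying at $p$.

Expand $\cov TT{f_j}$ as a sum over $p,p'\in D_j$. We use Lemma \ref{L-mix}(1) for the $O(\ell^2r^2)$ pairs with $|p-p'|\le\rho+r$, and Lemma \ref{L-mix}(2) for the others. This gives
$$
\cov TT{f_j}=\cov TT0+O(r^{-3}).
$$
Next, for $p\in D_j$ let $w_p:=(G-G(p))1_{B(p,\rho)}$, so that $\|Q(w_p)\|\le Cr^3/\ell$. We decompose
$$
G1_{\Omega_j}=G(p)1_{\Gamma^+}+w_p+w_p',
$$
where $w_p'$ is bounded by $10$ and supported in $\Gamma^+\setminus B(p,\rho)$. To these three terms we apply Lemma \ref{L-dec}(3), Lemma \ref{L-mix}(1) and Lemma \ref{L-mix}(2), respectively. We obtain
$$
\cov{T_p}{Q(G1_{\Omega_j})}{f_j}=\cov{T_p}{Q(w_p)}0+O(r^{-2}\ell^{-2})+O(r^{-130}\ell).
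$$
The same argument gives the same formula for $\cov{T_p}{Q(G)}0$. Summing over the $O(\ell^2)$ points of $D_j$, we find
$$
\cov T{Q(G1_{\Omega_j})}{f_j}=\cov T{Q(G)}0+O(r^{-2}).
$$
The covariance is positive semidefinite, so by (\ref{step2b})
$$
V_{f_j}(G1_{\Omega_j})\ge2\re\cov T{Q(G1_{\Omega_j})}{f_j}-\cov TT{f_j}\ge\nu_j(G)-Cr^{-2}.
$$
By (\ref{conj}) the left hand side is the same for $G=g$ and $G=\overline g$. Hence
\begin{equation}\label{step3}
V_{f_j}(g1_{\Omega_j})\ge\max\{\nu_j(g),\nu_j(\overline g)\}-Cr^{-2},\qquad j=1,2 .
\end{equation}

{\sf Step 4: the Hall conductance.} In (\ref{step2a}) we choose the $G\in\{g,\overline g\}$ for which $\nu_1(G)$ is smaller. Together with (\ref{DeltaPhi}), (\ref{step1}) and (\ref{step3}), this gives
$$
\Delta\Phi_\mu\ge|\nu_1(g)-\nu_1(\overline g)|-C/r .
$$
Let $K:=\sum_{p\in D_1}K_p(g)$. Then $\nu_1(g)-\nu_1(\overline g)=\omega([K^*,K])$. For $p\in D_1$, (K2) gives
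$$
K_p(g)=\ell^{-1}\big(K_p(x_1)+iK_p(x_2)\big)+\negl .
$$
By Lemma \ref{L-sigma} with $L=\ell-2\rho$,
$$
\omega([K^*,K])=\frac{2i}{\ell^2}\sum_{p,p'\in D_1}\omega\big([K_p(x_1),K_{p'}(x_2)]\big)+\negl=8\sigma+O(r/\ell).\qedhere
$$
\end{proof}

It remains to show that $\Phi_\mu$ is nearly a sum of local terms along the ring. The ring $\Sigma$ has width $r$. Delete its four corners, and delete transversal blocks of length $3r$ along its sides at intervals of $r^{21}$. In this way we obtain rectangles $\Sigma_1,\dots,\Sigma_J\subset\Sigma$ with the following properties:
\begin{itemize}
\item $J\le C\ell/r^{21}=Cr^{10}$, and the sets $\Sigma_j^+$ are pairwise disjoint;
\item each $\Sigma_j^+$ has diameter at most $Cr^{21}$ and at most $Cr^{22}$ sites;
\item the set $\Sigma':=\bigcup_j\Sigma_j$ satisfies $|\Sigma\setminus\Sigma'|\le Cr^2J\le Cr^{12}$.
\end{itemize}
We choose $y_j\in\Sigma_j$ and put
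$$
\gamma_j:=g(y_j),\qquad\Lambda_j(t):=F(-t1_{\Sigma_j}).
$$

\begin{lemma}\label{L-local}
For $0\le\mu\le2r^{33}$ and $|z|\le\lambda$ we have
$$
\Big|\Phi_\mu(z)-\sum_j\Lambda_j\big(\mu+\re(\gamma_jz)\big)\Big|\le Cr^{45}.
$$
\end{lemma}

\begin{proof}
The function $f_1$ is supported in the rectangle $\Omega_1$, and $f_2=-\mu$ on $\Omega_1^+$. By Lemma \ref{L-dec}(2),
$$
F(f_1)+F(f_2)=F(f_1+f_2)+\negl,\qquad\text{where }f_1+f_2=h-(\mu+h)1_\Sigma .
$$
Let $h'$ be equal to $h(y_j)=\re(\gamma_jz)$ on each $\Sigma_j^+$, and to $h$ elsewhere. Then
$$
\|h-h'\|_1\le CJ\cdot r^{22}\cdot r^{21}\cdot r^{-8}\le Cr^{45}.
$$
Put $f':=h'-\sum_j(\mu+h(y_j))1_{\Sigma_j}$. We have
$$
f_1+f_2-f'=(h-h')1_{\Z^2\setminus\Sigma'}-(\mu+h)1_{\Sigma\setminus\Sigma'},
$$
so $\|f_1+f_2-f'\|_1\le Cr^{45}+Cr^{33}r^{12}$. By (\ref{Lip}),
$$
\Phi_\mu(z)=F(f')-F(h')+O(r^{45}).
$$
For each $k$, the function $h'-\sum_{j<k}(\mu+h(y_j))1_{\Sigma_j}$ is admissible and constant on $\Sigma_k^+$. We can therefore apply Lemma \ref{L-dec}(2) once for each rectangle, and we obtain
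$$
F(f')=F(h')+\sum_j\Lambda_j\big(\mu+h(y_j)\big)+\negl .\qedhere
$$
\end{proof}

\begin{proof}[Proof of Theorem \ref{Main-1}]
We check Hypothesis \ref{H-abs} with $\lambda=r^{23}$ and $n=r^{10}$, so that $2n\lambda=2r^{33}$. The functions $\Lambda_j$ are convex. By (\ref{Lip}) their sum is Lipschitz with constant $M=q|\Sigma|\le Cr^{32}$. We also have $|\gamma_j|\le\sqrt2(\ell+r)/\ell\le2$. Lemma \ref{L-laplace} gives condition 1 with $\alpha=8|\sigma|-C/r$, and Lemma \ref{L-local} gives condition 2 with $E=Cr^{45}$. Proposition \ref{P-abs} now yields
$$
8|\sigma|-\frac Cr\le\frac{Cr^{32}}{r^{33}}+\frac{Cr^{45}}{r^{46}},
$$
that is, $|\sigma|\le C/r$.
\end{proof}

\section{Proof of Theorem \ref{Main-2}}

Let $X$, $a$ and $b$ be as in Definition \ref{D-kappa}, and put $Y:=B(0,R)\setminus X^+$. Then $|X|\le9r^{64}$, $|Y|\le9\exp(2r^{96})$ and $\dist(X,Y)>r$. By (\ref{cluster}),
$$
\kappa(r)\le A\,(81r^{64})^n\exp\big(2nr^{96}-cr^s\big).
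$$
Since $s>96$, this is smaller than $\exp(-r^{96})$ for all large $r$. Theorem \ref{Main-1} gives $|\sigma|\le C/r$ for all large $r$, so $\sigma=0$. If the correlations vanish beyond the distance $r_0$, then $\kappa(r)=0$ for $r\ge r_0$ and we conclude in the same way. \qed

\section{Proof of Theorem \ref{Main-3}}

Let $r$ be large. By Theorem \ref{Main-1} there are a rectangle $X\subset B(0,r^{32})$, a finite set $Y$ disjoint from $X^+$, and observables $a\in\Obs_X$, $b\in\Obs_Y$ of norm at most $1$, such that $|\omega(ab)-\omega(a)\omega(b)|>\exp(-r^{96})$. Pinsker's inequality gives
$$
S(X)+S(Y)-S(X\cup Y)\ge\tfrac12\big\|\omega|_{X\cup Y}-\omega|_X\otimes\omega|_Y\big\|^2\ge\tfrac12\exp(-2r^{96}).
$$
Weak monotonicity of the entropy \cite{LR}, applied to the disjoint sets $X$, $Y$ and $X^+\setminus X$, states that
$$
S(X\cup Y)+S(X^+)\ge S(Y)+S(X^+\setminus X).
$$
Adding the two inequalities gives (\ref{A0}). \qed

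\end{document}
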